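\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\newcommand{\QED}{\par\hfill\textsc{Q.E.D.}}

\begin{document}
\title{Proof that infinitely many elliptic curves\\ have rank five, and infinitely many rank six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

It is much easier to construct points on an elliptic curve than to prove that no further independent point exists. Elkies (arXiv:2608.25406) has given infinitely many curves over $\Q$ of rank at least $19$, and the heuristic of Park, Poonen, Voight and Wood (J. Eur. Math. Soc. 21, 2019) predicts that each integer up to $20$ is the exact rank of infinitely many. Yet this has been proved for very few integers. Over an arbitrary number field, rank $0$ is due to Mazur and Rubin (Invent. Math. 181, 2010), and rank $1$ to Koymans and Pagano (arXiv:2505.16910) and to Zywina (arXiv:2505.16960). Zywina treated rank $2$ over $\Q$ (arXiv:2502.01957), and then all ranks up to $4$ over all number fields in \textit{On the infinitude of elliptic curves over a number field with prescribed small rank} (arXiv:2602.10865). Savoie (arXiv:2608.13202) obtained rank $6$ over the field $\Q(i)$, with curves of $j$-invariant $1728$. As far as I know, no rank above $4$ has been shown to occur infinitely often over $\Q$. I prove here that \emph{over every number field there are infinitely many elliptic curves of rank exactly $5$, and infinitely many of rank exactly $6$, with pairwise distinct $j$-invariants}. This is Theorem 4.

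The upper bound for the rank comes from the argument of Euler's \textit{Theorematum quorundam arithmeticorum demonstrationes} (E98). Coprime factors of a square are squares, and this leads from one quartic equation to a companion equation and back, as from $a^4+2b^4$ to $c^4-8d^4$ in his Theorem 8. Today this is called descent by a $2$-isogeny. Zywina applies it to those members of a family for which all factors of the discriminant are prime. His hypotheses force the elliptic surface to have geometric genus $0$, and with a point of order $2$ the rank is then at most $4$. I use curves of the same shape as his example of rank $4$, but on K3 surfaces. Two things are then needed. The first is a family with five or six independent sections whose discriminant splits into linear factors; Theorem 2 supplies one. The second is a way to remove the many classes that the descent allows and that no section explains. Theorem 1 does this by an infinite descent on the specializations themselves: from a member whose Selmer groups are too large it produces another with smaller ones.

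Shrinking a Selmer group by auxiliary primes is an idea of Swinnerton-Dyer. It was developed for the Hasse principle, under Schinzel's hypothesis, by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer (Invent. Math. 134, 1998), and for $2$-isogenies by Bender and Swinnerton-Dyer (Proc. London Math. Soc. 83, 2001). Harpaz, Skorobogatov and Wittenberg (Compos. Math. 150, 2014) showed how the theorem of Green, Tao and Ziegler can replace that hypothesis in fibration arguments; see also Colliot-Th\'el\`ene and Skorobogatov (arXiv:2612.02859). Gaining sections by quadratic base changes, which is what lies behind Theorem 2, goes back to N\'eron.

Five lemmas come first. Throughout, $K$ is a number field and dimensions are taken over $\mathbb F_2$. A set $S$ of places is always finite and contains the archimedean places, and $\OO_S$ is the ring of $S$-integers. The letter $C$ always stands for $A-B$.

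\section*{Lemma 1}
Let $A,B\in K$ with $ABC\ne0$, and consider the $2$-isogenous curves
\[
E:\ y^2=x(x^2-2Ax+AB),\qquad E':\ y^2=x(x^2+4Ax+4AC).
\]
Let $\delta$ and $\delta'$ be the homomorphisms that send a point of $E$ or $E'$ to the square class of $x$, the point $(0,0)$ going to $AB$ or $AC$ respectively. For a place $v$ put $W_v=\delta E(K_v)$ and $W'_v=\delta'E'(K_v)$. Let $\Sel$ and $\Sel'$ be the groups of classes in $K^\times/K^{\times2}$ that lie in every $W_v$, respectively in every $W'_v$. These groups are finite, and:
\begin{enumerate}
\item[(a)] $\rank E(K)=\dim\delta E(K)+\dim\delta'E'(K)-2\le\dim\Sel+\dim\Sel'-2$;
\item[(b)] $W_v$ and $W_v'$ are exact annihilators of each other for the Hilbert symbol;
\item[(c)] $\dim\Sel-\dim\Sel'=\sum_v(\dim W_v-1)$.
\end{enumerate}

These facts are standard. Part (b) is Tate's local duality, and (c) is a formula of Cassels (J. reine angew. Math. 217, 1965). Parts (a) and (c) appear in this form as Lemmas 3.1 and 3.2 of arXiv:2602.10865.

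\section*{Corollary 1}
If equality holds in (a), the Tate--Shafarevich group of $E$ has no element of order $2$. Indeed, both Selmer groups then come from points, so the isogeny and its dual are both injective on Tate--Shafarevich groups.

\section*{Corollary 2}
At a finite place, $W_v$ and $W'_v$ do not change when $A$ and $B$ are moved slightly. Each class in $W_v$ is attained on an open set of points, hence at some $x$ where the cubic is a nonzero square, and this persists. So neither group can shrink, and by (b) neither can grow. At a real place they depend only on the signs of $A$, $B$, $C$, since these decide whether $x^2-2Ax+AB$ has a negative root.

\section*{Lemma 2}
Let $\p$ be a prime not dividing $2$, at which $A$ and $B$ are integral.
\begin{enumerate}
\item[(a)] If $ABC$ is a unit, then $W_\p$ and $W'_\p$ both consist of the classes of units.
\item[(b)] If $A$ is the square of a unit and $\ord C>0$, then $W_\p=1$ and $W'_\p=K_\p^\times/K_\p^{\times2}$.
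\item[(c)] If $A$ is a unit and $\ord B=1$, then $W'_\p=1$ and $W_\p=K_\p^\times/K_\p^{\times2}$.
\item[(d)] If $\ord A=1$ and $B$ is a unit, then $W_\p=\{1,AB\}$ and $W'_\p=\{1,AC\}$.
\end{enumerate}

\section*{Proof}
By Lemma 1(b), $|W_\p|\,|W'_\p|=4$. Note also that $E'$ arises from $E$ on replacing $(A,B,C)$ by $(-2A,-2C,-2B)$.

Suppose that $AB$ is a unit, and let $(x,y)\in E(K_\p)$ with $x\ne0$. If $\ord x<0$, the equation shows that $x$ is a square. If $\ord x>0$, it shows that $x$ has the class of $AB$. So $W_\p$ contains only classes of units. Applied to both curves, this gives (a).

Suppose further that $\ord C>0$. Then $AB\equiv A^2$ is a square, and only units $x$ remain to be considered. We have
\[
y^2=x\bigl((x-A)^2-AC\bigr).
\]
If $x\not\equiv A$, the second factor is a nonzero square, and hence so is $x$. If $x\equiv A$, then $x$ is a square whenever $A$ is. This proves (b). When $\ord C=1$, the case $x\equiv A$ cannot occur, because the right side would have valuation $1$. Applied to $E'$, this proves (c).

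In (d), the points $(0,0)$ give the nontrivial classes $AB$ and $AC$, and the product of the orders leaves room for no others.
\QED

\section*{Lemma 3}
Let $Z$ be a finite subset of $\OO_S$, and for each finite place $v\in S$ let $U_v\subset K_v^2$ be open and nonempty. Then there is a pair $(m,n)\in\OO_S^2$, lying in every $U_v$, such that the numbers $m-en$ with $e\in Z$ are totally positive and generate distinct prime ideals of $\OO_S$.

This is a consequence of Kai's extension of the Green--Tao--Ziegler theorem to number fields, \textit{Linear patterns of prime elements in number fields} (arXiv:2306.16983), Theorem 13.1 and Proposition 13.2. Over $\Q$ it is Proposition 1.2 of the paper of Harpaz, Skorobogatov and Wittenberg cited above.

\section*{Lemma 4}
Let $S$ contain the places above $2$. For coprime nonzero $a,b\in\OO_S$, write
\[
(a\,|\,b)=\prod_{\p\notin S,\ \p\mid b}\Bigl(\frac a\p\Bigr)^{\ord_\p b}.
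\]
Let $Z\subset\OO_S$ be a finite set whose nonzero differences are units, and put $L_e(m,n)=m-en$ for $e\in Z$. Let $z,\tilde z\in\OO_S^2$ be two pairs, at each of which the $L_e$ take nonzero, pairwise coprime values. Suppose that $L_e(\tilde z)/L_e(z)$ is a square in $K_v$ for all $e\in Z$ and $v\in S$. Then there is a single sign $\varepsilon$ such that
\[
\bigl(\zeta(\tilde z)\,|\,L_g(\tilde z)\bigr)=\varepsilon^{|I|}\,\bigl(\zeta(z)\,|\,L_g(z)\bigr)
\]
for every form $\zeta=u\prod_{e\in I}L_e$, with $u\in\OO_S^\times$ and $I\subset Z$, and every $g\in Z\setminus I$.

\section*{Proof}
Hilbert reciprocity gives $(a\,|\,b)(b\,|\,a)=\prod_{v\in S}(a,b)_v$. Hence $(u\,|\,L_g)$ has the same value at $z$ and at $\tilde z$, and so has $(L_e\,|\,L_g)(L_g\,|\,L_e)$ for $e\neq g$. If $\varepsilon_{eg}$ is the ratio of the two values of $(L_e\,|\,L_g)$, it follows that $\varepsilon_{eg}=\varepsilon_{ge}$. For distinct $e,e',g$, the identity
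\[
(g-e')L_e-(g-e)L_{e'}=(e-e')L_g
\]
has unit coefficients, and so $\varepsilon_{eg}=\varepsilon_{e'g}$. All the $\varepsilon_{eg}$ are therefore equal, and the claim follows by multiplicativity.
\QED

\section*{Remark}
That such symbols depend only on local data when the degree is even is familiar from Swinnerton-Dyer's work on pencils of conics. Lemma 3 gives no control over $\varepsilon$, so forms of odd degree will need separate treatment. The following notation is used in Lemma 5 and Theorem 1.

Call two binary quartic forms $A,B$ over $K$ a \emph{split pair} if $AB$ has eight distinct zeros in $\mathbb P^1(K)$, all zeros of $C$ lie in $\mathbb P^1(K)$, and $A$ takes a square value at each zero of $C$. Multiple zeros of $C$ are allowed. Let $Z_A,Z_B,Z_C$ be the three disjoint sets of zeros, $Z$ their union, and $L_e$ a linear form vanishing at $e\in Z$. For $z\in K^2$ with $ABC(z)\ne0$, let $E_z$, $\Sel(z)$ and $\Sel'(z)$ be the objects of Lemma 1 formed with $A(z)$ and $B(z)$.

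Let $H$ be the group, modulo squares, of forms
\[
\zeta=u\prod_{e\in I}L_e,\qquad u\in K^\times,\quad I\subset Z_A\cup Z_B,
\]
and let $H'$ be the corresponding group with $I\subset Z_A\cup Z_C$. Call $\zeta$ even or odd according to the parity of $|I|$. The classes $AB\in H$ and $AC\in H'$ are even. Put
\begin{align*}
G&=\{\zeta\in H:\ \zeta\text{ is even and takes a square value at every zero of }C\},\\
G'&=\{\zeta\in H':\ \zeta\text{ is even and takes a square value at every zero of }B\}.
\end{align*}

These definitions do not depend on coordinates. Until the end of Theorem 1 we may therefore assume that $Z\subset K$ and $L_e=m-en$. Fix a set $S_0$, containing the places above $2$, such that $\OO_{S_0}$ is a principal ideal domain containing $Z$, in which the nonzero differences of $Z$ and the leading coefficients of $A,B,C$ are units. For $S\supset S_0$, let $H_S$ and $H_S'$ be the subgroups in which $u\in\OO_S^\times$.

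Call $(S,z)$ \emph{admissible} if $S\supset S_0$, $z\in\OO_S^2$, and the $L_e(z)$ are totally positive and generate distinct primes $\pi_e$ of $\OO_S$. Lemma 2 then applies at every prime outside $S$: part (d), (c) or (b) at $\pi_e$, according as $e$ lies in $Z_A$, $Z_B$ or $Z_C$, and part (a) elsewhere. Thus a class in $\Sel(z)$ has even valuation outside $S$ and the divisors of $AB(z)$. So evaluation at $z$ identifies a subgroup $\Sigma(z)\subset H_S$ with $\Sel(z)$, and likewise a subgroup $\Sigma'(z)\subset H'_S$ with $\Sel'(z)$. Let $\Sigma_+(z)$ and $\Sigma'_+(z)$ be their subgroups of even elements.

For $\zeta\in H_S$ and $g\in Z_A\cup Z_C$, let $\zeta_g$ be $\zeta$ if $g\notin I$, and $\zeta AB$ with its square factors removed if $g\in I$. It has the parity of $\zeta$ and is not divisible by $L_g$. Put $J_g(\zeta,z)=(\zeta_g(z)\,|\,L_g(z))$. By Lemma 2,
\begin{equation}\label{member}
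\zeta\in\Sigma(z)\iff
\begin{cases}
\zeta(z)\in W_v&\text{for all }v\in S,\text{ and}\\
J_g(\zeta,z)=1&\text{for all }g\in Z_A\cup Z_C.
\end{cases}
\end{equation}
The group $\Sigma'(z)$ has the same description, with $W'_v$ in place of $W_v$ and with $B$ and $C$ exchanged.

\section*{Lemma 5}
Let $(S,z)$ be admissible, $\xi\in\Sigma(z)$ and $f\in Z_C$. Let $\q\notin S$ be a prime and $w\in\OO_\q^2$ a pair such that $L_f(w)$ has valuation $1$, the other $L_e(w)$ are units, and $\xi(w)$ is not a square. Then there is an admissible $(S\cup\{\q\},\tilde z)$, with $\tilde z$ arbitrarily close to $z$ at the finite places of $S$, such that:
\begin{enumerate}
\item[(i)] every $\zeta\in\Sigma(\tilde z)$ lies in $H_S$, and $\zeta(w)$ is a square in $K_\q$;
\item[(ii)] $\Sigma_+(\tilde z)\subset\Sigma_+(z)$ and $\Sigma'_+(\tilde z)\subset\Sigma'_+(z)$;
\item[(iii)] $\dim\Sigma(\tilde z)-\dim\Sigma'(\tilde z)=\dim\Sigma(z)-\dim\Sigma'(z)-1$.
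\end{enumerate}
The same holds with primed and unprimed groups exchanged and with $f\in Z_B$.

\section*{Proof}
By Lemma 3, choose an admissible $(S\cup\{\q\},\tilde z)$ close to $z$ at the finite places of $S$ and close to $w$ at $\q$. For all $v\in S$ we may assume that the ratios $L_e(\tilde z)/L_e(z)$ are squares in $K_v$, and that $W_v$ and $W'_v$ are the same for $z$ and $\tilde z$. This uses Corollary 2 of Lemma 1, and total positivity at the real places.

The pair $\tilde z$ lies in $\OO_S^2$. In $\OO_S$, the number $L_e(\tilde z)$ generates a prime $\tilde\pi_e$ for $e\ne f$, and $L_f(\tilde z)$ generates $\q\tilde\pi_f$. All symbols $J_g$ below are taken relative to $S$, so that $J_f(\,\cdot\,,\tilde z)$ is a product of two Legendre symbols. Lemma 4 gives a sign $\varepsilon$ with
\begin{equation}\label{change}
J_g(\zeta,\tilde z)=\varepsilon^{\deg\zeta}J_g(\zeta,z)
\end{equation}
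for $\zeta\in H_S$, and the same for $H'_S$.

For the curve $E_{\tilde z}$ we have $W_\q=1$, by Lemma 2(b). The $L_e(\tilde z)$ with $e\in Z_A\cup Z_B$ are units at $\q$. So the constant factor of any $\zeta\in\Sigma(\tilde z)$ has even valuation at $\q$, and (i) follows. Such a $\zeta$ has $J_g(\zeta,\tilde z)=1$ for every $g\in Z_A\cup Z_C$; for $g=f$ both Legendre symbols are $1$. If $\zeta$ is even, \eqref{change} and \eqref{member} give $\zeta\in\Sigma(z)$. This is the first half of (ii).

For the second half, let $\zeta=u\prod_{e\in I}L_e\in\Sigma'_+(\tilde z)$, and put $j=\ord_\q u$. We compute the Hilbert symbol of $\xi(\tilde z)$ and $\zeta(\tilde z)$ at every place.
\begin{itemize}
\item At $v\in S$ it is $1$, since $\xi(\tilde z)\in W_v$ and $\zeta(\tilde z)\in W'_v$.
\item At $\tilde\pi_g$ with $g\in Z_B$ it is $1$, since $\zeta(\tilde z)$ is a square there.
\item At $\tilde\pi_g$ with $g\in Z_A\cup Z_C$ we may replace $\xi$ by $\xi_g$, since $AB(\tilde z)\in W_{\tilde\pi_g}$. The symbol is therefore the Legendre symbol of $\xi_g(\tilde z)$ if $g\in I$, and is $1$ otherwise.
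\item At $\q$, where $\xi(\tilde z)$ is a nonsquare unit, it is $(-1)^j$ if $f\notin I$. If $f\in I$, it is $(-1)^j$ times the Legendre symbol of $\xi(\tilde z)$.
\item At the remaining primes it is $1$, since both numbers are units.
\end{itemize}
The product of these symbols is $1$. Since $J_g(\xi,z)=1$ and $|I|$ is even, \eqref{change} gives
\[
1=(-1)^j\prod_{g\in I}J_g(\xi,\tilde z)=(-1)^j\,\varepsilon^{|I|\deg\xi}=(-1)^j .
\]
So $j$ is even and $\zeta\in H'_S$. The primed versions of \eqref{change} and \eqref{member} now give $\zeta\in\Sigma'(z)$.

In the sum of Lemma 1(c), the places of $S$ contribute equally for $z$ and $\tilde z$, and $\tilde\pi_e$ contributes for $\tilde z$ what $\pi_e$ does for $z$. The only other nonzero term is $-1$, at $\q$ for $\tilde z$. This proves (iii).

The exchanged statement has the same proof, with parts (b) and (c) of Lemma 2 trading places.
\QED

\section*{Theorem 1}
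Let $A,B$ be a split pair, $\p$ a prime of $K$, and $U\subset K_\p^2$ a nonempty open set. Then there is a pair $z\in K^2\cap U$, with $ABC(z)\ne0$, such that
\[
\Sel(z)\subset\{\zeta(z):\zeta\in G\},\qquad \Sel'(z)\subset\{\zeta(z):\zeta\in G'\},
\]
and such that the torsion subgroup of $E_z(K)$ has order $2$.

\section*{Proof}
By Merel's theorem (Invent. Math. 124, 1996), only finitely many rational primes occur as orders of $K$-rational points on elliptic curves over $K$. Enlarge $S_0$ so that it contains $\p$ and all places above these primes.

If $(S,z)$ is admissible and $e\in Z_A$, then $E_z$ has reduction of type III at $\pi_e$. Its group of points over the completion thus has a pro-$p$ subgroup of index $2$, where $p$ is the residue characteristic. Since $E_z(K)$ has no point of order $p$, its torsion subgroup is generated by $(0,0)$.

By Lemma 3 there are admissible $(S,z)$ with $z\in U$. Choose one for which
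\[
\bigl(\dim\Sigma_+(z)+\dim\Sigma'_+(z),\ \ \dim\Sigma(z)+\dim\Sigma'(z)\bigr)
\]
is least in the lexicographic order. Suppose that some $\xi\in\Sigma(z)$ does not lie in $G$. We shall find an admissible pair with $\tilde z\in U$ and a smaller value. In both cases below, $\varpi$ is a uniformizer at $\q$.

\section*{Case 1}
Let $\xi$ be even. Then $\xi(f,1)$ is a nonsquare in $K$ for some $f\in Z_C$, and so it is a nonsquare unit at some prime $\q\notin S$. Apply Lemma 5 with $w=(f+\varpi,1)$. By (ii) neither group of even elements grows, and by (i) the element $\xi$ is lost. So the first entry decreases.

\section*{Case 2}
Let $\xi$ be odd. Take any $f\in Z_C$. Since $\OO_S^\times$ is finitely generated, there is a prime $\q\notin S$ at which all its elements are squares. Let $\nu$ be a nonsquare unit at $\q$, and put $w=\nu\cdot(f+\varpi,1)$. For $e\ne f$, the value $L_e(w)\equiv\nu(f-e)$ is a nonsquare unit. Hence an element of $H_S$ takes a square value at $w$ exactly when it is even, and Lemma 5 applies.

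By (ii), the first entry does not increase. By (i) and (ii), $\Sigma(\tilde z)\subset\Sigma_+(z)$, so that $\dim\Sigma(\tilde z)\le\dim\Sigma(z)-1$. Then (iii) gives $\dim\Sigma'(\tilde z)\le\dim\Sigma'(z)$. So the second entry decreases.

Both cases contradict the choice of $(S,z)$. Hence $\Sigma(z)\subset G$. The exchanged form of Lemma 5 gives $\Sigma'(z)\subset G'$ in the same way.
\QED

\section*{Theorem 2}
Let $(a_i,b_i)$, for $i=1,2,3$, be points over $K$ on the circle $a^2+b^2=2$. Put
\[
c_i=a_ib_i,\qquad d_i=a_i^2-1=1-b_i^2,\qquad\text{so that}\qquad c_i^2+d_i^2=1 .
\]
Assume that $c_1^2,c_2^2,c_3^2$ are distinct and nonzero, and that $d_1d_2\ne0$. Put $r=6$ if $d_3\ne0$, and $r=5$ if $d_3=0$. Define
\[
\lambda=\frac{c_1^2-c_3^2}{c_1^2-c_2^2},\qquad
A=\frac{4t(t-1)(t-\lambda)}{c_2^2-c_1^2},\qquad
B=(t^2-\lambda)^2+c_1^2A,
\]
and regard $A$ and $B$ as quartic forms in $(m,n)$, where $t=m/n$. Then $A,B$ is a split pair. We have $Z_A=\{0,1,\lambda,\infty\}$, and the zeros of $B$ and of $C$ are respectively
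\[
\beta_{\sigma\tau}=\frac{c_1+\sigma c_3}{c_1+\tau c_2},\qquad
\gamma_{\sigma\tau}=\frac{d_1+\sigma d_3}{d_1+\tau d_2}\qquad(\sigma,\tau=\pm).
\]
The curve $y^2=x(x^2-2Ax+AB)$ has nonconstant $j$-invariant and rank at least $r$ over $K(t)$.

\section*{Proof}
Put
\[
X_1=t^2-\lambda,\qquad X_2=t^2-2t+\lambda,\qquad X_3=t^2-2\lambda t+\lambda .
\]
Then $X_1^2-X_2^2=4t(t-1)(t-\lambda)$ and $X_1^2-X_3^2=4\lambda t(t-1)(t-\lambda)$. Therefore
\begin{equation}\label{squares}
B-c_i^2A=X_i^2\qquad(i=1,2,3).
\end{equation}
Since $\lambda\ne0,1$, the four zeros of $A$ are distinct, and $X_1$ vanishes at none of them. So $A,B,C$ are pairwise coprime, and so are $X_1$ and $X_2$. From \eqref{squares} we obtain
\[
B=\frac{c_1^2X_2^2-c_2^2X_1^2}{c_1^2-c_2^2},\qquad
-C=\frac{d_1^2X_2^2-d_2^2X_1^2}{d_1^2-d_2^2},
\]
and both are monic of degree $4$ in $t$. The two factors $c_1X_2\pm c_2X_1$ of $B$ are coprime, and
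\[
(c_1+\tau c_2)(c_1X_2+\tau c_2X_1)=\bigl((c_1+\tau c_2)t-c_1\bigr)^2-c_3^2 .
\]
So $B$ has the four distinct zeros $\beta_{\sigma\tau}$. The value of $\lambda$ is unchanged when every $c_i$ is replaced by $d_i$, so the same computation gives the zeros of $C$. They are four simple zeros if $r=6$, and two double zeros if $r=5$. At each of them $A=B$, and \eqref{squares} becomes $d_1^2A=X_1^2$. Thus $A$ is a square there, and the pair is split.

For $s=a_i$ or $s=b_i$ we have $s^2(2-s^2)=c_i^2$. By \eqref{squares}, the point
\[
P_s=\Bigl(\frac B{s^2},\ \frac{BX_i}{s^3}\Bigr)
\]
lies on the curve. The numbers $s^2=1\pm d_i$ take exactly $r$ values, and we keep one point for each.

To prove these points independent we use Shioda's height formula (Comment. Math. Univ. St. Pauli 39, 1990, Theorem 8.6). The discriminant is $64A^3B^2C$, of degree $24$, and the equation is everywhere minimal. So the surface is a K3 surface, with $\chi=2$. Its singular fibres are of type III over $Z_A$ and of type $\mathrm I_2$ over $Z_B$. Over $Z_C$ they are of type $\mathrm I_1$ if $r=6$, and $\mathrm I_2$ if $r=5$. The multiplicative fibres show that $j$ is not constant. For distinct sections $P,Q$ that do not meet the zero section, the formula reads
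\[
\langle P,P\rangle=4-\tfrac12k(P,P),\qquad
\langle P,Q\rangle=2-(P\cdot Q)-\tfrac12k(P,Q).
\]
Here $k(P,Q)$ counts the reducible fibres in which both sections pass through the singular point of the Weierstrass cubic.

The coordinates of $P_s$ are forms of degrees $4$ and $6$, so $P_s$ does not meet the zero section. It misses the singular point $(0,0)$ over $Z_A$, and passes through it over all four points of $Z_B$. Over $Z_C$ the singular point has $x=A=B$, and $P_s$ passes through it only if $s^2=1$. That happens for none of our points if $r=6$, and for one if $r=5$.

Two of our sections never meet. Where $B\ne0$ their $x$-coordinates differ. Where $B=0$ they cross the exceptional curve at different points, because their values of $x/B$ differ. The $r$ points are therefore pairwise orthogonal. Each has height $2$, except that the one with $s^2=1$ has height $1$. So they are independent.
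\QED

\section*{Theorem 3}
For each $r\in\{5,6\}$, the three points in Theorem 2 can be chosen so that the following holds. There are a prime $\p$ and a nonempty open set $U\subset K_\p^2$ such that every $z\in K^2\cap U$ satisfying the conclusion of Theorem 1 has
\[
\dim\Sel(z)\le4,\qquad\dim\Sel'(z)\le r-2 .
\]

\section*{Proof}
On the circle take $Q=(\frac75,\frac15)$ and $Q^*=(\frac15,-\frac75)$. They give $(c,d)=(\frac7{25},\frac{24}{25})$ and its negative. Take $R=(\frac{17}{13},\frac7{13})$ if $r=6$, and $R=(1,1)$ if $r=5$. Choose distinct primes $\p_+,\p_-,\p$ of residue characteristic greater than $12$, at which $c(Q)$, $d(Q)$, $c(R)$ and $c(Q)^2-c(R)^2$ are units, and also $d(R)$ if $r=6$. We prescribe the reductions of the three points, and one valuation, as follows.
\[
\begin{array}{c|ccc|l}
 &(a_1,b_1)&(a_2,b_2)&(a_3,b_3)&\\ \hline
\p_+&Q&Q&R&\ord(d_1-d_2)=1\\
\p_-&Q&Q^*&R&\ord(d_1+d_2)=1\\
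\p&R&Q&R&\ord(d_1-d_3)=1
\end{array}
\]
If $r=5$, the third point is taken to be exactly $(1,1)$. These conditions can be met locally, because $d$ is a local coordinate on the reduced circle wherever $ab\ne0$. They can then be met over $K$, by weak approximation on the circle. The hypotheses of Theorem 2 follow from them.

Write $L_e=m-en$ for finite $e$, and $L_\infty=n$. An element $\zeta=u\prod_{e\in I}L_e$ of $G$ or $G'$ is determined by $I$, since the condition at any one zero fixes the class of $u$. So it suffices to restrict the sets $I$. We shall use the involution $t\mapsto\lambda/t$, which exchanges
\[
0\leftrightarrow\infty,\qquad 1\leftrightarrow\lambda,\qquad
\beta_{\sigma\tau}\leftrightarrow\beta_{-\sigma,-\tau},\qquad
\gamma_{\sigma\tau}\leftrightarrow\gamma_{-\sigma,-\tau}.
\]

Fix $\tau=\pm$ and work at $\p_\tau$, where $\ord\lambda=-1$. The elements of
\[
N_\tau=\{0,\ 1,\ \beta_{+\tau},\ \beta_{-\tau},\ \gamma_{+\tau},\ \gamma_{-\tau}\}
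\]
are integral, with residues $0$, $1$, $\frac12(1\pm c_3/c_1)$ and $\frac12(1\pm d_3/d_1)$. If $r=5$, the last two elements are the same zero. Distinct zeros in $N_\tau$ have distinct residues. Indeed $c_3$ is a unit, so is $d_3$ if $r=6$, and so is
\[
c_3^2-c_1^2=d_1^2-d_3^2=c_3^2d_1^2-c_1^2d_3^2 .
\]
By the involution, the finite zeros outside $N_\tau$ have valuation $-1$, and so have their differences.

Let $\zeta\in G$, and choose zeros $f\in N_\tau$ and $f'\notin N_\tau$ of $C$. If $\zeta\in G'$, choose zeros of $B$ instead. The number
\begin{equation}\label{ratio}
\frac{\zeta(f,1)}{\zeta(f',1)}=\prod_{e\in I,\ e\ne\infty}\frac{f-e}{f'-e}
\end{equation}
is a square. A factor has valuation $1$ if $e\in N_\tau$, and $0$ otherwise. Hence, for both $G$ and $G'$,
\begin{equation}\label{three}
|I|,\quad|I\cap N_+|,\quad|I\cap N_-|\quad\text{are even.}
\end{equation}

From now on we work at $\p$, and put
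\[
M=\{0,\ \lambda,\ \beta_{-+},\ \beta_{--},\ \gamma_{-+},\ \gamma_{--}\}.
\]
The three conditions \eqref{three} and the condition that $|I\cap M|$ be even are linearly independent, both on subsets of $Z_A\cup Z_B$ and on subsets of $Z_A\cup Z_C$. For $\infty$ lies in none of $N_+,N_-,M$; the point $\lambda$ lies only in $M$; and $N_+$ and $N_-$ cut out different nonempty sets.

\section*{Case 1}
Let $r=6$, so that $\ord\lambda=1$. The reciprocals of the zeros outside $M$ have the distinct residues $0$, $1$, $\frac12(1\pm c_2/c_1)$ and $\frac12(1\pm d_2/d_1)$. The elements of $M$ are $\lambda$ times these reciprocals. So the difference of two finite zeros has valuation $1$ if both lie in $M$, and $0$ otherwise.

Use \eqref{ratio} again, now with $f\in M$ and $f'\notin M$. It shows that $|I\cap M|$ is even, for $G$ and for $G'$. In each case we have four independent conditions on the subsets of a set of eight elements. Hence $\dim G\le4$ and $\dim G'\le4$, and we may take $U=K_\p^2$.

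\section*{Case 2}
Let $r=5$. Then $Z_A\cup Z_C$ has six elements, and \eqref{three} gives $\dim G'\le3$.

At $\p$ we have $c_1\equiv c_3=1$, $d_3=0$ and $\ord d_1=1$, so that $\ord(c_1-1)=2$. Thus $\lambda$, $\beta_{-+}$ and $\beta_{--}$ have valuation $2$, the two zeros of $C$ have valuation $1$, and $1$, $\beta_{++}$ and $\beta_{+-}$ are units. For $\zeta\in G$ and $f\in Z_C$, it follows that
\[
\ord u+|I\cap M|=\ord\zeta(f,1)\equiv0\pmod 2 .
\]

Let $U$ be the set of $z\in\OO_\p^2$ at which every $L_e$ is a unit. It is open, and it is nonempty because the residue field has more than $12$ elements. For $z\in U$, the number $ABC(z)$ is a unit. If $\zeta\in G$ and $\zeta(z)\in\Sel(z)$, then $\ord u=\ord\zeta(z)$ is even by Lemma 2(a), and so $|I\cap M|$ is even. Together with \eqref{three}, this gives $\dim\Sel(z)\le4$.
\QED

\section*{Theorem 4}
Let $K$ be any number field, and let $r=5$ or $r=6$. There are infinitely many elliptic curves $E$ over $K$, with pairwise distinct $j$-invariants, such that
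\[
E(K)\cong\Z/2\Z\times\Z^r
\]
and the Tate--Shafarevich group of $E$ has trivial $2$-primary part.

\section*{Proof}
Take the family, the prime $\p$ and the set $U$ of Theorem 3. Since $A$ and $B$ are quartic forms, $E_z$ is isomorphic over $K$ to the fibre at $t=m/n$, where $z=(m,n)$. The $j$-invariant is not constant. By Silverman's specialization theorem (J. reine angew. Math. 342, 1983, Theorem C), the $r$ points of Theorem 2 therefore stay independent in all but finitely many fibres over $K$.

Let a finite set of $j$-invariants be given. Only finitely many $t\in\mathbb P^1(K)$ give a singular fibre, a fibre in which the points become dependent, or a fibre with one of these invariants. Remove the corresponding lines from $U$, and apply Theorem 1 to the nonempty open set that remains. The resulting curve $E_z$ has a new $j$-invariant and a torsion subgroup of order $2$. By Lemma 1(a) and Theorem 3,
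\[
r\le\rank E_z(K)\le\dim\Sel(z)+\dim\Sel'(z)-2\le4+(r-2)-2=r .
\]
So the rank is $r$, and Corollary 1 of Lemma 1 gives the assertion on the Tate--Shafarevich group.
\QED

\section*{Corollary 1}
Together with Zywina's theorem, this shows that each of the integers $0,1,\dots,6$ is the rank of infinitely many elliptic curves over every number field, and in particular over $\Q$. The question for ranks $r\ge7$ is not settled here.

\section*{Corollary 2}
Silverman's theorem gives injectivity of specialization on the whole group of sections, outside finitely many fibres. So the elliptic K3 surfaces of Theorem 3 have rank exactly $5$ and $6$ over $K(t)$, and each has infinitely many fibres over $K$ in which the rank does not jump.

\end{document}
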